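# Almost every Lie algebra is Einstein

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all large $n$ we determine the dimension of the variety of $n$-dimensional Lie algebras and identify its unique largest component. A generic real point of that component is the Lie algebra of an Einstein solvmanifold. We also find the exact dimensions of the sets of Einstein and non-Einstein nilradicals among all nilpotent Lie algebras, and the exact number of moduli of $n$-dimensional Lie algebras.

## 1. Introduction

Call a real Lie algebra *Einstein* if its simply connected group has a left-invariant Einstein metric. A real nilpotent Lie algebra is an *Einstein nilradical* if it has a *nilsoliton*, that is, an inner product with Ricci operator $c\,\mathrm{Id}+D$ for a derivation $D$. These algebras are the nilradicals of Einstein solvmanifolds [L1, L2].

Jablonski [J] asks: *how are the Einstein and non-Einstein nilradicals distributed among nilpotent Lie algebras?* The open problems in Lauret's survey [L2] ask whether either property has probability one in some sense.

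### Previous results

Heber [H] related Einstein solvmanifolds to geometric invariant theory. Eberlein [E], Jablonski [J] and Nikolayevsky [Ni] showed that a generic *two-step* algebra of a given type is an Einstein nilradical. Will [W] and Jablonski [J] constructed families of indecomposable non-Einstein nilradicals, with $O(n)$ parameters in dimension $n$. Oscari [O] found two-step examples of most types.

An answer for all nilpotent algebras, or all Lie algebras, requires knowing which families of Lie algebras are largest. This problem goes back to Kirillov and Neretin [KN]. Adapting Sims's enumeration of $p$-groups [S], Neretin [Ne] proved that $n$-dimensional Lie algebras depend on $\frac2{27}n^3+O(n^{8/3})$ parameters.

Li–Qiao [LQ] and Su–Xia [SX] recently proved that almost all finite $p$-groups have class two. The bounds in [LQ] are uniform in the prime, so the Lazard correspondence can be used to improve Neretin's error term to $O(n^2)$. These theorems do not identify the generic Lie algebra, because the groups corresponding to Lie algebras are a vanishing proportion of all $p$-groups.

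### New results

Let $\mathcal L_n\subset\operatorname{Hom}(\Lambda^2\mathbb C^n,\mathbb C^n)$ be the variety of Lie brackets, and let $\mathcal N_n$ be the subvariety of nilpotent ones.

A *tensor of type $(p,q)$* is a linear map $\beta:\Lambda^2V\to W$ with $\dim V=q$ and $\dim W=p$. It defines a two-step nilpotent algebra and a solvable algebra,
$$\mathfrak n(\beta)=V\oplus W,\qquad \mathfrak s(\beta)=\langle h\rangle\ltimes\mathfrak n(\beta),$$
where $h$ acts by the derivation $\Delta$ equal to $1$ on $V$ and $2$ on $W$. The tensor is *stable* if its orbit under the complex group $SL(V)\times SL(W)$ is closed and its stabilizer is finite. Put
$$f(p,q)=p\binom{q+1}2,\qquad g(p,q)=p\binom q2-p^2-q^2+1,$$
$$\nu(n)=\max_{p+q=n}f(p,q),\qquad \mu(n)=\max_{p+q=n}g(p,q),\qquad q_n=\Big\lfloor\frac{2n+1}3\Big\rfloor .$$
Then $\nu(n)=f(n-q_n,q_n)$, and
$$\nu(n)=\tfrac2{27}n^3+\tfrac19n^2+O(n),\qquad \mu(n)=\tfrac2{27}n^3-\tfrac23n^2+O(n).$$
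Both $\nu(n)-\nu(n-1)$ and $\mu(n)-\mu(n-1)$ equal $\frac29n^2+O(n)$.

The following theorems hold for all sufficiently large $n$.

**Theorem A (all Lie algebras).**

1. $\dim\mathcal L_n=\nu(n)+q_n$. Exactly one irreducible component has this dimension. It is the closure of the set of algebras $\mathfrak s(\beta)$ with $\beta$ of type $(n-q_n,q_n-1)$.
2. The real brackets that are Einstein form a set of dimension $\nu(n)+q_n$. Those that are not Einstein form a set of dimension exactly $\nu(n)$.
3. Outside a set of dimension $\nu(n-1)+O(n)$, every bracket is isomorphic to $\mathfrak n(\beta)$ or $\mathfrak s(\beta)$ with $\beta$ stable.

**Theorem B (nilpotent Lie algebras).**

1. $\dim\mathcal N_n=\nu(n)$, and the Einstein nilradicals form a set of dimension $\nu(n)$.
2. The non-Einstein nilradicals form a set of dimension exactly
$$\nu(n-1)+3n-6 .$$
Outside a subset of smaller dimension, they are three-step nilpotent and all their derivations are nilpotent.

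The *number of moduli* of a $GL_n$-invariant set $X$ of brackets is
$$\operatorname{mod}X=\max_k\,(\dim X^{(k)}-k),$$
where $X^{(k)}$ is the union of the $k$-dimensional orbits in $X$.

**Theorem C (isomorphism classes).** The sets $\mathcal L_n$ and $\mathcal N_n$, and the set of Einstein nilradicals, each have exactly $\mu(n)$ moduli. Each of the following sets has $\mu(n-1)+O(n)$ moduli:

- the real Lie algebras other than two-step Einstein nilradicals;
- the non-Einstein nilradicals;
- the indecomposable two-step non-Einstein nilradicals.

In particular, choose a real Lie bracket of norm one at random, using top-dimensional Hausdorff measure. With probability one it is solvable, not nilpotent, and Einstein. A random nilpotent bracket is an Einstein nilradical with probability one. The generic algebras in Theorems A and C differ because $\mathfrak s(\beta)$ has far fewer automorphisms than a two-step algebra, so its orbit is larger.

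Throughout, "almost every" refers to dimension and does not assert density, since the varieties are reducible. We do not compute the threshold for $n$.

### Method

A version of Sims's argument reduces the nilpotent problem to algebras with about $2n/3$ generators. For these, the Jacobi identity forces linear syzygies among the components of the bracket. Proposition 5 shows that each noncentral direction in $[L,L]$ therefore costs quadratically many parameters. Proposition 2 gives a comparable bound for non-stable tensors. Section 5 passes to arbitrary Lie algebras using the nilshadow and a root decomposition.

### Conventions

We work over $\mathbb C$ unless stated otherwise. The integer $n$ is large and implied constants are absolute. Counting parameters means applying the fibre-dimension inequality to constructible sets. Finitely many discrete choices cost nothing.

The real sets in the theorems are semialgebraic, so their dimensions equal those of their complex Zariski closures. Upper bounds therefore pass from $\mathbb C$ to $\mathbb R$. Our lower bounds do too, since they come from Zariski open subsets of affine spaces through maps defined over $\mathbb R$.

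Write $L^1=L$ and $L^{k+1}=[L,L^k]$. A nilpotent algebra has *type $(p,q)$* if $L^2$ has dimension $p$ and codimension $q$. Its *leading tensor* is the induced surjection $\Lambda^2(L/L^2)\to L^2/L^3$. A pair $(p,q)$ is *balanced* if
$$0.65\le q/(p+q)\le0.68 .$$

For $p+q=n$ we have
$$f(p-1,q+1)-f(p,q)=\tfrac12(q+1)(2n-3q-2). \tag{1}$$
Also $\frac12pq^2=\frac2{27}n^3-\frac12(q-\frac{2n}3)^2(q+\frac n3)$. So the maxima $\nu(n)$ and $\mu(n)$ occur at $q=2n/3+O(1)$, and every such $q$ attains them up to $O(n)$.

## 2. Stable tensors

A *derivation* of $\beta$ is a pair $(A,B)\in\mathfrak{gl}(V)\times\mathfrak{gl}(W)$ such that
$$B\beta(v,v')=\beta(Av,v')+\beta(v,Av').$$
For $z\in W^*$, we write $z\beta$ for the two-form $z\circ\beta$.

If $\beta$ is real, with coordinates $c_{ij}^k$ in orthonormal bases, the Ricci operator of $\mathfrak n(\beta)$ has the diagonal blocks
$$-\tfrac12\sum_{j,k}c_{ij}^kc_{i'j}^k\ \text{ on }V,\qquad \tfrac14\sum_{i,j}c_{ij}^kc_{ij}^{k'}\ \text{ on }W, \tag{2}$$
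and no off-diagonal block. The next lemma is standard; compare [H, E].

**Lemma 1.** *Let $\beta$ be stable.*

(a) *Every derivation of $\beta$ is a scalar pair $(\lambda,2\lambda)$. In particular $\beta$ is onto.*

(b) *Every real form of $\mathfrak n(\beta)$ is an Einstein nilradical, and every real form of $\mathfrak s(\beta)$ is Einstein.*

*Proof.* (a) The trace-free part of a derivation multiplies $\beta$ by a scalar. That scalar is zero, since otherwise $0$ would lie in the orbit closure. The stabilizer is finite, so the trace-free part vanishes.

(b) Let $\mathfrak g$ be a real form of $\mathfrak s(\beta)$, and take $h\in\mathfrak g\setminus[\mathfrak g,\mathfrak g]$. Then $\operatorname{ad}h$ acts by distinct scalars $0,c,2c$ on the quotients of the derived series, so it is diagonalizable. Its trace is real, so $c$ is real. Thus $\mathfrak g=\mathfrak s(\beta')$ for a real stable tensor $\beta'$. Likewise, a real form of $\mathfrak n(\beta)$ is defined by its own leading tensor. So we may assume that $\beta$ is real.

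The orbit map of a stable point is proper. Hence the norm attains a minimum on the real $SL(V)\times SL(W)$-orbit. At the minimum, both blocks in (2) are scalar. After scaling they equal $-2p$ and $q$, so
$$\mathrm{Ric}_{\mathfrak n}=-(4p+q)\,\mathrm{Id}+(2p+q)\Delta .$$
Take $h$ to be a unit vector orthogonal to $\mathfrak n(\beta)$. The Ricci operator of $\mathfrak s(\beta)$ is $\mathrm{Ric}_{\mathfrak n}-(\operatorname{tr}\Delta)\Delta$ on $\mathfrak n(\beta)$ and $-\operatorname{tr}\Delta^2$ on $h$. Both equal $-(4p+q)$. ∎

**Proposition 2.** *Let $(p,q)$ be balanced and $n=p+q$. The non-stable tensors of type $(p,q)$ have codimension at least*
$$\min\Big\{\binom{q-2}2-p+1,\ \ pq-3n+7\Big\}.$$

*Proof.* Put $K=300$, $J=6(K+1)$, $i_0=\lfloor q/5\rfloor$ and $k_0=\lfloor p/5\rfloor$. A *slice* of $\beta$ is a map $\beta(v,\cdot)$ with $v\ne0$, or a form $z\beta$ with $z\ne0$. Consider four conditions.

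**(E1)** Some slice $z\beta$ has rank at most $2$. This has codimension at least $\binom{q-2}2-(p-1)$.

**(E2)** Some slice $\beta(v,\cdot)$ has rank at most $2$. This has codimension at least $(p-2)(q-3)-(q-1)=pq-3n+7$.

**(E3)** Two slices have rank at most $2J$, where the two $v$'s or $z$'s are independent if the slices are of the same kind. These vectors and slices depend on $O(n)$ parameters. Prescribing them fixes at least $2\min\{\binom q2,pq\}-O(n)$ coordinates of $\beta$. So the codimension is at least $0.4n^2$.

**(E4)** In some bases, at least $2n^2$ of the coordinates $c_{ij}^k$ with $i<j$ vanish. The bases depend on at most $n^2$ parameters, so the codimension is at least $n^2$.

It suffices to show that a tensor satisfying none of these conditions is stable. Suppose it is not. By the Hilbert–Mumford criterion [MFK], there are bases and integers
$$a_1\le\dots\le a_q,\qquad b_1\le\dots\le b_p,\qquad \sum a_i=\sum b_k=0,$$
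not all zero, such that $c_{ij}^k=0$ whenever $a_i+a_j+b_k<0$.

Call $(i,j,k)$ *admissible* if $a_i+a_j+b_k\ge0$; we allow $i=j$. If a triple is not admissible, then $c_{i'j'}^{k'}=0$ for all $i'\le i$, $j'\le j$ and $k'\le k$. Define
$$\pi=(1,q-1,p-1),\qquad \pi'=(q-2,q-1,1),$$
$$\sigma_r=(r,q-J,p-J),\qquad \sigma_r'=(q-J,q-J,r),$$
$$\tau=(K,i_0,k_0),\qquad \tau'=(i_0,i_0,K).$$
Since (E1) and (E2) fail, $\pi'$ and $\pi$ are admissible. Since (E3) fails, so are $\sigma_2$, $\sigma_2'$ and at least one of $\sigma_1,\sigma_1'$. Since (E4) fails, so are $\tau$ and $\tau'$, because $K(i_0-K)k_0$ and $K\binom{i_0}2$ exceed $2n^2$.

Define a probability distribution on admissible triples as follows.

- Choose an admissible pair among $\{\sigma_1,\pi'\}$ and $\{\pi,\sigma_1'\}$, and give each member mass $4/n$.
- Give each of $\sigma_2,\sigma_2'$ mass $4K/n$.
- Divide the remaining mass equally between $\tau$ and $\tau'$.

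Let $P(i)$ be the expected number of the first two entries that are at most $i$. Let $Q(k)$ be the probability that the third entry is at most $k$. We claim that
$$P(i)>2i/q\quad(1\le i<q),\qquad Q(k)>k/p\quad(1\le k<p). \tag{3}$$
Both $2/q$ and $1/p$ lie strictly between $8/(3n)$ and $4/n$. We check four ranges.

- For indices at most $K$, use $P(1),Q(1)\ge4/n$ and $P(2),Q(2)\ge4K/n$.
- For $K\le i<i_0$ and $K\le k<k_0$, both $P(i)$ and $Q(k)$ are at least $\frac12-O(1/n)>\frac25$.
- For $i_0\le i<q-J$ and $k_0\le k<p-J$, both $2-P(i)$ and $1-Q(k)$ are at most $16(K+1)/n=8J/(3n)$.
- For $i\ge q-J$ and $k\ge p-J$, only $\pi$ or $\pi'$ contributes to $2-P(i)$ and $1-Q(k)$. Both quantities are $0$ at distance $1$ from the last index, at most $4/n$ at distance $2$, and at most $8/n$ at distance $3$ or more.

This proves (3). Summation by parts now gives
$$0\le\mathbb E(a_i+a_j+b_k)=-\sum_{i<q}\Big(P(i)-\frac{2i}q\Big)(a_{i+1}-a_i)-\sum_{k<p}\Big(Q(k)-\frac kp\Big)(b_{k+1}-b_k)<0,$$
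a contradiction. ∎

## 3. Counting nilpotent Lie algebras

### Reduction to balanced types

This subsection adapts the argument of Sims [S]; see also [Ne].

**Lemma 3.** *Let $\beta:\Lambda^2U\to W$ be onto. Let $d_j$ be the maximum of $\dim\beta(\Lambda^2U')$ over $j$-dimensional subspaces $U'\subset U$. Let $s\ge1$ be least with $d_s=\dim W$. Then $0=d_1<d_2<\dots<d_s$. Consequently $s\le\dim W+1$, and $d_j\le\dim W-s+j$ for all $j\ge1$.*

*Proof.* Each maximum is attained on a dense open set. So for a generic basis of $U$, every nonempty set $I$ of basis vectors has brackets spanning a space $W_I$ of dimension $d_{|I|}$.

Suppose $d_j=d_{j+1}$. Then $W_I=W_{I\cup\{v\}}$ whenever $|I|=j$. Exchanging one vector at a time shows that all $W_I$ with $|I|\in\{j,j+1\}$ coincide. Every pair of basis vectors lies in such a set, so $d_j=\dim W$. ∎

**Proposition 4.** *There is $\eta>0$ such that the brackets of unbalanced type in $\mathcal N_n$ form a set of dimension at most $(\frac2{27}-\eta)n^3$.*

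*Proof.* Let $L$ be nonabelian of type $(p,q)$. Apply Lemma 3 to its leading tensor, so that $s\le\min(q,p+1)$. Lift a generic basis of $L/L^2$ to $v_1,\dots,v_q\in L$.

For $l<s$ we can choose $a(l)\le l$ so that the elements $m_l=[v_{a(l)},v_{l+1}]$ are independent modulo $L^3$. Extend them to a basis $m_1,\dots,m_p$ of $L^2$ with $[L,m_l]\subset\langle m_{l+1},\dots,m_p\rangle$. The basis of $L$ costs $n^2$ parameters, and $s$ and the $a(l)$ are discrete.

Let $H$ be the subalgebra generated by $v_1,\dots,v_s$. Then $L^2=H^2+L^3$. The Jacobi identity gives $[H^k,L]\subset(\operatorname{ad}H)^kL\subset[H,L^k]$. By induction $L^k=H^k+L^{k+1}$ for all $k\ge2$, so $L^2\subset H$.

We claim that the bracket is determined by

(i) all the $[v_i,v_j]$;

(ii) the $[v_i,m_l]$ with $i\le s$ and $l\ge i-1$.

These data determine $\operatorname{ad}v_i$ for $i\le s$, by induction on $i$. Indeed, if $l\le i-2$ then $\operatorname{ad}m_l=[\operatorname{ad}v_{a(l)},\operatorname{ad}v_{l+1}]$ is already known. Hence they determine $\operatorname{ad}x$ for all $x\in H$. Together with (i), this gives the whole bracket.

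The data (ii) involve at most $\frac16(p^3-(p-s)^3)+O(n^2)$ parameters.

For (i), split the $v_i$ into $O(n^{1/3})$ blocks of size $O(n^{2/3})$. By Lemma 3, the brackets within a union of two blocks span a subspace of $L^2$ of dimension at most $p-s+O(n^{2/3})$. Choosing all these subspaces costs $O(n^{8/3})$ parameters. So (i) involves at most $\frac12q^2(p-s)+O(n^{8/3})$ parameters.

Put $x=q/n$, $y=1-x$ and $u=(p-s+1)/n$. The total is at most $n^3\Phi+O(n^{8/3})$, where
$$\Phi=\tfrac12x^2u+\tfrac16(y^3-u^3),\qquad \max(0,y-x)\le u\le y .$$
As a function of $u\ge0$, $\Phi$ increases up to $u=x$ and then decreases. Hence:

- If $x\ge\frac12$, then $\Phi\le\frac12x^2y\le\frac2{27}$, with equality only at $x=\frac23$.
- If $\frac13\le x\le\frac12$, then $\Phi\le\frac13x^3+\frac16y^3\le\frac1{16}$, by convexity.
- If $x\le\frac13$, then $u\ge y-x\ge x$, so $\Phi\le\frac12xy^2-\frac13x^3<\frac2{27}$.

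Compactness finishes the proof. ∎

### The cost of a noncentral commutator

A *syzygy* of a tensor $\beta$ is an element $\sum x_i\otimes z_i\in V^*\otimes W^*$ such that $\sum x_i\wedge z_i\beta=0$ in $\Lambda^3V^*$.

Suppose $x_1,\dots,x_b\in V^*$ are independent. Counting monomials shows that the map $(\Lambda^2V^*)^b\to\Lambda^3V^*$, $(\omega_i)\mapsto\sum x_i\wedge\omega_i$, has
$$\text{rank }\ \sum_{i=1}^b\binom{q-i}2\qquad\text{and kernel of dimension at most }\ q\binom{b+1}2. \tag{4}$$

Let $\mathcal N(p,q,t)$ be the set of nilpotent brackets of type $(p,q)$ for which $L^2\cap Z(L)$ has codimension $t$ in $L^2$. Here $Z(L)$ is the centre.

**Proposition 5.** *Let $q>p$ and $n=p+q$. Every $L\in\mathcal N(p,q,t)$ has $\dim L^3\le t(t+3)/2$, and*
$$\dim\mathcal N(p,q,t)\le f(p,q)-t\Big[\binom q2-\frac{n(t+3)}2-p\Big].$$

*Proof.* Fix $M=L^2$, at a cost of $pq$ parameters. Apply Lemma 3 to $\Lambda^2L\to M$. Since $q\ge p+1$, a generic complement $V$ of $M$ satisfies $[V,V]=M$. For fixed $V$ this is an open condition on the bracket, and these open sets cover. So we may fix $V$ at no cost.

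The bracket is determined by its restrictions
$$\beta:\Lambda^2V\twoheadrightarrow M,\qquad \rho:V\otimes M\to M,$$
since these give $\operatorname{ad}V$ and hence $\operatorname{ad}[V,V]$.

Let $T\subset M^*$ be the annihilator of $M\cap Z(L)$, so $\dim T=t$. For $\zeta\in M^*$, the Jacobi identity on $V$ says that $\zeta\circ\rho\in V^*\otimes T$ is a syzygy of $\beta$. View these syzygies as maps $V\to T$. Their images span $T$, because an element commuting with $V$ is central.

*Step 1: the choices of $\rho$, given $\beta$ and $T$.* The map $z\mapsto z\beta$ is injective. Choose a basis of the space of forms $T\beta$ with distinct lexicographic leading monomials $e_1,\dots,e_t$.

Every cubic monomial divisible by some $e_i$ is the leading monomial of an element of $V^*\wedge T\beta$. There are $q-2$ cubic monomials divisible by $e_i$, and at most $i-1$ of them are divisible by an earlier $e_j$. Thus $V^*\otimes T\to\Lambda^3V^*$ has rank at least $t(q-2)-\binom t2$. Its kernel has dimension at most $t(t+3)/2$.

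It follows that $\rho$ depends on at most $p\,t(t+3)/2$ parameters. Since $L^3=[V,M]$, we also get $\dim L^3=\operatorname{rank}\rho\le t(t+3)/2$.

*Step 2: the choices of $\beta$ and $T$.* Choose syzygies $\sigma_1,\dots,\sigma_r\in V^*\otimes T$ whose images successively span a strictly increasing chain
$$0=T_0\subset T_1\subset\dots\subset T_r=T.$$
Put $t_j=\dim T_j$ and $b_j=t_j-t_{j-1}$. Choose a basis $z_1,\dots,z_t$ of $T$ adapted to the chain, at a cost of $tp$ parameters.

Write $\sigma_j=\sum_{i\le t_j}x_{ji}\otimes z_i$. This costs $qt_j$ parameters. The $b_j$ forms $x_{ji}$ with $i>t_{j-1}$ are independent, since $\sigma_j$ maps $V$ onto $T_j/T_{j-1}$.

Suppose the forms $z_i\beta$ with $i\le t_{j-1}$ have been chosen. By (4), the syzygy equation for $\sigma_j$ leaves at most $q\binom{b_j+1}2$ parameters for the next $b_j$ forms. So the syzygies and the forms $z_1\beta,\dots,z_t\beta$ together cost at most
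$$q\sum_j\Big[t_j+\binom{b_j+1}2\Big]\le q\sum_j\Big[b_j+b_jt_{j-1}+\binom{b_j+1}2\Big]=q\,\frac{t(t+3)}2 .$$
The remaining components of $\beta$ cost $(p-t)\binom q2$.

The total is $pq+tp+(p-t)\binom q2+n\,t(t+3)/2$, as claimed. ∎

For balanced types we have $t\le p\le0.35n$ and $q\ge0.65n$. So the square bracket in Proposition 5 is at least $n^2/30$. For $t\le12$ it is at least $0.2n^2$. Therefore
$$\dim\mathcal N(p,q,t)\le f(p,q)-\frac{tn^2}{30},\qquad\text{and}\qquad \dim\mathcal N(p,q,t)\le f(p,q)-0.4n^2\ \text{ if }t\ge2. \tag{5}$$

## 4. The non-Einstein nilradicals

Let $(p,q)$ be balanced and $n=p+q$. We first describe $\mathcal N(p,q,1)$ exactly.

Put $M=L^2$ and $Z=M\cap Z(L)$. Write $L=V\oplus M$ and $M=\mathbb Cm_0\oplus Z$. Nilpotency gives $[L,M]\subset Z$. So the bracket has the form
$$[v,v']=\omega(v,v')\,m_0+\gamma(v,v'),\qquad [v,m_0]=\psi(v),\qquad Z\text{ central}. \tag{6}$$
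Here $\gamma:\Lambda^2V\to Z$, and both $\omega\in\Lambda^2V^*$ and $\psi:V\to Z$ are nonzero. The Jacobi identity is equivalent to $\psi\wedge\omega=0$, that is, to
$$\omega=x\wedge y\ne0,\qquad \psi=x\otimes w_1+y\otimes w_2 \tag{7}$$
for some $x,y\in V^*$ and $w_1,w_2\in Z$.

The choices of $M,Z,\omega,\psi,\gamma$ involve $pq$, $p-1$, $2q-3$, $2(p-1)$ and $(p-1)\binom q2$ parameters respectively. The bracket determines $M$ and $Z$, so the count is exact. Thus $\mathcal N(p,q,1)$ is irreducible, consists of three-step algebras, and satisfies
$$\dim\mathcal N(p,q,1)=f(p-1,q)+3n-6. \tag{8}$$

In the next lemma we also allow $\psi=0$.

**Lemma 6.** *Let $q=2n/3+O(1)$, and let $L$ be given by (6) and (7) with $\gamma$ generic.*

(a) *If $\psi\ne0$, all derivations of $L$ are nilpotent, and no real form of $L$ is an Einstein nilradical.*

(b) *If $\psi=0$ and $2p<q$, then $L$ is indecomposable and two-step. If its defining data are real, it is not an Einstein nilradical.*

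*Proof.* Put $V'=\ker x\cap\ker y$ and $\gamma'=\gamma|_{\Lambda^2V'}$. For generic $\gamma$, the following hold.

- The tensor $\gamma'$ is stable, and $z\gamma'$ has rank greater than $2$ for all nonzero $z\in Z^*$. This follows from Proposition 2 and the count for (E1).
- $\dim\gamma(v,V')\ge2$ for all nonzero $v\in V$. Otherwise some $\gamma(v,\cdot)$ has rank at most $3$, a condition of codimension at least $(p-4)(q-4)-q$.

Put $\mathfrak k=V'\oplus M$. Among the two-forms obtained by composing the leading tensor of $L$ with a functional, only the multiples of $x\wedge y$ have rank at most $2$. So $\mathfrak k$ and $Z=[\mathfrak k,\mathfrak k]$ are invariant under automorphisms, and hence under derivations.

Let $D$ be a semisimple derivation. By Lemma 1(a), it acts as a scalar $\lambda$ on $\mathfrak k/M$ and as $2\lambda$ on $Z$. Thus $\mathfrak k=\mathfrak k_\lambda+M$, where $\mathfrak k_\lambda$ is the $\lambda$-eigenspace in $\mathfrak k$.

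Suppose $\xi=v+m$, with $0\ne v\in V$ and $m\in M$, is an eigenvector with eigenvalue $\lambda'\ne\lambda$. Then $[\xi,\mathfrak k_\lambda]\subset Z$ has eigenvalue $\lambda+\lambda'\neq2\lambda$, so it vanishes. Hence $[\xi,\mathfrak k]=[\xi,M]$ has dimension at most $1$. But it contains $\gamma(v,V')$, a contradiction. So $D=\lambda$ on $L/L^2$, and $D=k\lambda$ on $L^k/L^{k+1}$.

(a) On $0\ne L^3\subset Z$ we get $3\lambda=2\lambda$, so $D=0$. By Jordan decomposition, every derivation is nilpotent. The derivation of a nilsoliton is symmetric, so it would vanish and the metric would be Einstein. This is impossible on a nonabelian nilpotent algebra [M].

(b) A nontrivial direct sum decomposition would give a semisimple derivation that is not scalar on $L/L^2$. So $L$ is indecomposable.

For a nilsoliton, the Ricci operator would be scalar on $M$ and on $M^\perp$. Choose orthonormal bases in which the first component of the bracket is $r\,x_1\wedge x_2$, with $r\ne0$. By (2), $\mathrm{Ric}=r^2/2$ on $M$. Comparing traces in (2) gives $\mathrm{Ric}=-pr^2/q$ on $M^\perp$. But the first diagonal entry on $M^\perp$ is at most $-r^2/2$. This forces $2p\ge q$, a contradiction. ∎

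**Proof of Theorem B.** By Proposition 4 and (5), the unbalanced types and the strata with $t\ge2$ have dimension less than $\nu(n-1)$.

For balanced $(p,q)$, the stratum $t=0$ consists of the algebras $\mathfrak n(\beta)$ with $\beta$ onto. It has dimension $pq+p\binom q2=f(p,q)$. By Proposition 2, its non-stable part has dimension at most
$$\max\{f(p-1,q)+3q+p-4,\ \ f(p,q-1)+3n-7\}\le\nu(n-1)+3n-7.$$
The real points of its stable part are Einstein nilradicals, by Lemma 1.

By (8), the largest strata with $t=1$ have dimension $\nu(n-1)+3n-6$, which is less than $\nu(n)$. They have $q=2n/3+O(1)$, so Lemma 6(a) applies to their generic points. Both parts of the theorem follow. ∎

## 5. Arbitrary Lie algebras

Call a subset of $\mathcal L_n$ *negligible* if its dimension is at most $\nu(n)-2n^2$.

Call a tensor *$R$-tame* if both of the following hold.

- For every derivation $(A,B)$, there is a scalar $\lambda$ such that $A-\lambda$ and $B-2\lambda$ have rank at most $R$.
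- Every syzygy has rank at most $R$ as an element of $V^*\otimes W^*$.

For fixed $R$, the derivations and syzygies of an $R$-tame tensor form spaces of dimension $O(p+q)$. If $q>R$, the image of the tensor has codimension at most $R$: consider derivations $(0,B)$ with $B$ vanishing on the image.

A finite-field counterpart of the derivation part of the next lemma appears in [SX].

**Lemma 7.** *For every $C$ there is $R$ such that the following holds for large $n$. If $p,q\ge n/4$ and $p+q\le n$, the tensors of type $(p,q)$ that are not $R$-tame have codimension at least $Cn^2$.*

*Proof.* Take an integer $r\ge40(C+1)$ and put $R=4r$. A derivation or syzygy violating tameness depends on at most $n^2$ parameters. Once fixed, it imposes linear conditions on $\beta$. It suffices to find $rn^2/40$ independent ones.

A syzygy of rank greater than $R$ imposes at least $r\binom{q-r}2$ conditions, by (4).

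Suppose $\operatorname{rank}(A-\lambda)\le R<\operatorname{rank}(B-2\lambda)$. Then $(B-2\lambda)\beta$ vanishes on $\Lambda^2\ker(A-\lambda)$. This gives at least $R\binom{q-R}2$ conditions.

Finally, suppose $\operatorname{rank}(A-\lambda)>R$ for all $\lambda$. We can successively choose $v_1,\dots,v_r$ so that $v_1,Av_1,\dots,v_r,Av_r$ are independent. Indeed, if the process stopped with span $U$, then $A$ would act as a scalar $\lambda$ modulo $U$ on a complement of $U$. That would give $\operatorname{rank}(A-\lambda)\le2\dim U\le R$.

Complete these $2r$ vectors to a basis with vectors $y_j$. The equations
$$\beta(Av_i,y_j)=B\beta(v_i,y_j)-\beta(v_i,Ay_j)$$
express $r(q-2r)p$ coordinates of $\beta$ in terms of the others. ∎

**Lemma 8.** *There are constants $E,R$ with the following property. Call a nilpotent algebra of dimension at most $n$ good if its leading tensor is $R$-tame and has type $(p,q)$ with $p,q\ge0.3n$ and $p+q\ge n-E$. Then for each $d\le n$, the brackets in $\mathcal N_d$ that are not good form a set of dimension at most $\nu(n)-5n^2$.*

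*Proof.* If $d\le n-25$, adding an abelian summand embeds $\mathcal N_d$ in $\mathcal N_{n-25}$. By Theorem B, this has dimension $\nu(n)-\frac{50}9n^2+O(n)$.

Let $d>n-25$. By Proposition 4 and (5), we may discard the unbalanced types and the strata with $t\ge160$. In the remaining strata, $\dim L^3$ is bounded, by Proposition 5. This gives the numerical conditions for a suitable $E$.

Such a bracket is determined by three pieces of data: a basis adapted to $L^3\subset L^2$, the components of all brackets along $L^3$, and the leading tensor. The first two cost at most $(E+1)n^2$ parameters. Now apply Lemma 7 with $C=E+6$. ∎

The next proof uses the nilshadow construction of Auslander and Green [AG].

**Lemma 9.** *Outside a negligible set, every $L\in\mathcal L_n$ has a semisimple derivation $D$, with eigenspaces $L_a$, such that $L_0$ is a Cartan subalgebra and one of the following holds.*

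(I) *$L_0$ has codimension $O(1)$.*

(II) *$L_1\oplus L_2$ has codimension $O(1)$, and $\dim L_1,\dim L_2\ge n/4$.*

*Proof.* Let $\mathfrak r$ be the radical of $L$ and $N$ its nilradical, so that $[L,\mathfrak r]\subset N$. Choose a Cartan subalgebra $\mathfrak c$ of $L$. Let $\mathfrak r=\bigoplus\mathfrak r_\alpha$ be the generalized root decomposition under $\mathfrak c$. Then $\mathfrak r_0\subset\mathfrak c$, and $\mathfrak r_\alpha\subset N$ for $\alpha\ne0$.

For $x\in\mathfrak r$ with component $x_0\in\mathfrak r_0$, let $\phi(x)$ act on $\mathfrak r_\alpha$ as the scalar $\alpha(x_0)$. The $\phi(x)$ are commuting derivations of $\mathfrak r$ with images in $N$, and $\phi(N)=0$. Hence $\{x-\phi(x):x\in\mathfrak r\}$ is a subalgebra of $\phi(\mathfrak r)\ltimes\mathfrak r$. In other words,
$$[x,y]'=[x,y]-\phi(x)y+\phi(y)x$$
defines a solvable Lie algebra $\mathfrak u$ on the vector space $\mathfrak r$. It is still graded by the $\mathfrak r_\alpha$.

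The operator $[x,\cdot]'$ maps $\mathfrak u$ into $N$, and acts on $N$ as $\operatorname{ad}x-\phi(x)$. So it is nilpotent for $x\in N$ and for $x\in\mathfrak r_0$. These elements span $\mathfrak u$. By the theorems of Lie and Engel, $\mathfrak u$ is nilpotent.

We count the brackets $L$ for which $\mathfrak u$ is not good. Put $d=\dim\mathfrak r$. The map $\phi$ is given by an eigenbasis and $d$ linear forms, so it costs at most $2n^2$ parameters. By Lemma 8, the resulting brackets $\mathfrak r$ on $\mathbb C^d$ lie in a $GL_d$-invariant set of dimension at most $\nu(n)-3n^2$.

Up to isomorphism, there are finitely many choices of a Levi factor together with a $d$-dimensional representation of it. Fix matrices for each choice. Then $L$ is determined by one of these choices, a basis realizing it, and the bracket of $\mathfrak r$ in that basis. The basis costs $n^2$ parameters. So these brackets $L$ form a negligible set.

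Now suppose $\mathfrak u$ is good. Choose $h\in\mathfrak c$ on which no nonzero root of $L$ vanishes, and let $D$ be the semisimple part of $\operatorname{ad}h$. Then $L_0=\mathfrak c$, and $D|_{\mathfrak r}$ is a derivation of $\mathfrak u$.

By tameness there is $\lambda$ such that, with at most $R$ exceptions in each case, the eigenvalues of $D$ are $\lambda$ on $\mathfrak u/\mathfrak u^2$ and $2\lambda$ on $\mathfrak u^2/\mathfrak u^3$. If $\lambda=0$, we get (I). Otherwise we get (II) after rescaling $h$. In both cases the codimension is at most $E+2R$. ∎

**Proposition 10.** *Outside a set of dimension at most $\nu(n-1)+O(n)$, every non-nilpotent $L\in\mathcal L_n$ is isomorphic to $\mathfrak s(\beta)$ with $\beta$ stable.*

*Proof.* We treat the two cases of Lemma 9.

**Case (I).** Write $L=L_0\oplus F$, where $F$ is the sum of the other eigenspaces. Then $e=\dim F$ is bounded, and $e\ge1$ because $L$ is not nilpotent. The decomposition costs $O(n)$ parameters. So do the brackets $L_0\otimes F\to F$ and $\Lambda^2F\to L$. Since $L_0$ is nilpotent, Theorem B bounds the total by $\nu(n-e)+O(n)$.

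**Case (II).** Write $L=V\oplus W\oplus F$, where $V=L_1$, $W=L_2$, and $F$ is the sum of the other eigenspaces. Let their dimensions be $q,p,e$. Then $e$ is bounded, and $e\ge1$ because $L_0\subset F$. Let $\beta:\Lambda^2V\to W$ be the restriction of the bracket.

Fix the decomposition and an eigenbasis of $F$, at a cost of $2pq+O(n)$ parameters. Record which of these basis vectors have eigenvalue $-1$, $0$, $3$ or $4$.

Apart from those of $\beta$, every nonzero structure constant has an index in $F$. There are $O(n^2)$ such constants. So by Lemma 7, after discarding a negligible set, we may assume that $\beta$ is $R'$-tame for a constant $R'$.

We claim that, given $\beta$, the rest of the bracket depends on only $O(n)$ parameters. There are $O(n)$ structure constants with at least two indices in $F$; choose these first. By the grading, those with exactly one index in $F$ describe the following maps.

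- *The action of $L_0$ on $V$ and $W$.* Each basis vector of $L_0$ acts as a derivation of $\beta$. By tameness, this costs $O(n)$ parameters.
- *The map $V\otimes W\to L_3$.* Each component is a syzygy of $\beta$. By tameness, this costs $O(n)$ parameters.
- *The maps $L_{-1}\otimes W\to V$ and $\Lambda^2W\to L_4$.* For $y\in L_{-1}$ or $y\in W$, the identity
$$[y,\beta(v,v')]=[[y,v],v']+[v,[y,v']]$$
determines $[y,\cdot]$ on the image of $\beta$ from data already chosen. That image has codimension at most $R'$ in $W$, so $O(n)$ parameters remain.

This proves the claim. The total is therefore at most
$$p\binom q2+2pq+O(n)=f(p,q+1)+O(n)\le\nu(n-e+1)+O(n).$$
This is small enough if $e\ge2$, or if $(p,q)$ is unbalanced.

Suppose then that $e=1$ and $(p,q)$ is balanced, so $p+q=n-1$. If $\beta$ is not stable, Proposition 2 lowers the count by $\min\{\binom q2,pq\}-O(n)$. It becomes at most
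$$\max\{f(p-1,q+1),\,f(p,q)\}+O(n)\le\nu(n-1)+O(n).$$

If $\beta$ is stable, the line $F=L_0$ acts on $V\oplus W$ by multiples of $\Delta$, by Lemma 1(a). The action is nonzero because $L$ is not nilpotent. Hence $L\cong\mathfrak s(\beta)$. ∎

**Proof of Theorem A.** Part 3 follows from Proposition 10 and the proof of Theorem B.

For $p+q=n-1$, let $\mathcal S_{p,q}$ be the set of brackets isomorphic to some $\mathfrak s(\beta)$ with $\beta$ stable of type $(p,q)$. When nonempty, it is irreducible.

The choices of $h,V,W,\beta$ involve $n+q(p+1)+p(q+1)+p\binom q2$ parameters. For a given bracket, the possible elements $h$ form the coset $h+V+W$, of dimension $n-1$. Each of them determines $V$, $W$ and $\beta$. Hence
$$\dim\mathcal S_{p,q}=p\binom q2+2pq+n=f(p,q+1)+q+1 .$$
By (1), the function $k\mapsto f(n-k,k)+k$ has a unique maximum, at $k=q_n$. The corresponding set $\mathcal S_{n-q_n,\,q_n-1}$ is nonempty by Proposition 2. Together with Theorem B and Proposition 10, this proves part 1.

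The real points of every $\mathcal S_{p,q}$ are Einstein, by Lemma 1. So the real brackets that are neither nilpotent nor Einstein have dimension at most $\nu(n-1)+O(n)<\nu(n)$. The nonabelian nilpotent brackets have dimension $\nu(n)$, and none is Einstein [M]. This proves part 2. ∎

## 6. Proof of Theorem C

The orbit of $L$ has dimension $n^2-\dim\operatorname{Der}L$. We also use a standard fact about algebraic group actions: the number of moduli of an invariant constructible set is the least dimension of a constructible subset meeting every orbit. To obtain such a subset, take subvarieties transverse to the orbits and use Noetherian induction.

A negligible set has at most $\nu(n)-2n^2<\mu(n-1)$ moduli, so it can be ignored.

**Nilpotent algebras.** By Proposition 4 and Lemma 8, we may assume that $L$ is good and of balanced type $(p,q)$.

If $L=\mathfrak n(\beta)$ with $\beta$ stable, then $\operatorname{Der}L=\mathbb C\Delta\oplus\operatorname{Hom}(V,W)$. So these algebras have exactly
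$$f(p,q)+pq+1-n^2=g(p,q)$$
moduli. The maximum over $(p,q)$ is $\mu(n)$.

By Proposition 2, (5) and (8), the other brackets of type $(p,q)$ form a set of dimension at most $f(p,q)-\min\{\binom q2,pq\}+O(n)$. A derivation is determined by its values on $q$ generators. By tameness, the maps induced on $L/L^2$ by derivations form a space of dimension $O(n)$. So $\dim\operatorname{Der}L\le pq+O(n)$. The number of moduli of these brackets is therefore at most
$$g(p,q)-\min\Big\{\binom q2,pq\Big\}+O(n)=\max\{g(p-1,q),\,g(p,q-1)\}+O(n)\le\mu(n-1)+O(n).$$
In particular, $\operatorname{mod}\mathcal N_n=\mu(n)$.

**Non-nilpotent algebras.** We use the proof of Proposition 10.

In Case (I), $L$ is determined up to isomorphism by the isomorphism class of $L_0$ and $O(n)$ further parameters. This gives at most $\mu(n-e)+O(n)$ moduli.

In Case (II), $L$ is determined by the $GL(V)\times GL(W)$-orbit of a tame tensor and $O(n)$ further parameters. Tame tensors have stabilizers of dimension $O(n)$. So this gives at most $g(p,q)+O(n)\le\mu(n-e)+O(n)$ moduli.

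In both cases $e\ge1$. With Lemma 1, this proves the first sentence of Theorem C and all the upper bounds in the second.

**Lower bound.** Take $p=\lceil n/3\rceil-1$ and $q=n-p$, so that $2p<q$. Lemma 6(b) gives a set of indecomposable two-step non-Einstein nilradicals of dimension at least $pq+(p-1)\binom q2$. Each has $\dim\operatorname{Der}L\ge pq$. So the number of moduli is at least
$$(p-1)\binom q2+2pq-n^2=g(p-1,q)+O(n)=\mu(n-1)+O(n).$$
This family lies in all three sets listed in the theorem. ∎
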